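% Claude. Autonomous unpublished manuscript
\magnification=\magstep1
\input amstex
\documentstyle{amsppt}
\define\Z{\Bbb Z}
\define\Q{\Bbb Q}
\define\F{\Bbb F}
\define\G{\widehat{\Bbb G}}
\define\CP{\Bbb CP^\infty}
\define\m{\frak m}
\define\can{\operatorname{can}}
\define\colim{\operatorname{colim}}
\define\Col{\operatorname{Col}}
\define\map{\operatorname{map}}
\define\Res{\operatorname{Res}}
\define\Tr{\operatorname{Tr}}
\define\tr{\operatorname{tr}}
\define\trf{\operatorname{trf}}

\topmatter
\title
Units and Eisenstein series in the algebraic K-theory of topological K-theory
\endtitle
\date
\enddate
\abstract
We show that the unit map from $BBU_\otimes$ to $K(ku)$ is surjective in
$K(2)$-homology at every prime, and prove the analogue at all heights. This is
a splitting principle for $2$-vector bundles. We then prove an explicit
reciprocity law for regulators from $K(ku)$ to Morava $E$-theory. For $p\ge5$
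it yields a map $K(ku)\to\Sigma^{-1}L_{K(2)}tmf$ that takes the rational
determinant classes to Eisenstein series.
\endabstract
\endtopmatter

\document

\head Introduction \endhead

We study how much of the algebraic $K$-theory $K(ku)$ is accounted for by the
units of $ku$. This spectrum is regarded as a form of elliptic cohomology,
because its homotopy modulo $p$ and $v_1$ is $v_2$-periodic \cite{AR02},
\cite{Au10}. Its cocycles are the virtual $2$-vector bundles of \cite{BDR04},
\cite{BDRR11}. Those of rank one give a ring map
$$
w\:\Sigma^\infty_+BBU_\otimes=\Sigma^\infty_+BSL_1(ku)\to K(ku)\,.
$$
Let $\delta_k\in K_{2k+1}(ku)$ be the image of the Bott generator of
$\pi_{2k}BU_\otimes$, for $k\ge1$. Ausoni and Rognes \cite{AR12} proved that
these determinant classes rationally span the homotopy of the fiber of
$K(ku)\to K(\Z)$. They also expressed the hope that the rational invariants of
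$2$-vector bundles would lead to modular forms.

Two questions remain. Do the units also account for the $v_2$-periodic part of
$K(ku)$? And is there a map that turns the $\delta_k$ into modular forms? We
answer both affirmatively. Let $E_m$ be a Lubin--Tate spectrum of height $m$
over $\overline{\F}_p$.

\proclaim{Theorem 0.1}
(a) At every prime, $w_*\:K(2)_*(BBU_\otimes)\to K(2)_*(K(ku))$ is surjective.

(b) The homomorphism $w^*\:E_2^*(K(ku))\to E_2^*(BBU_\otimes)$ is injective.

(c) More generally, let $n\ge1$ and let $R_n$ be the infinite cyclotomic
extension of the $T(n)$-local sphere, so that $R_1=KU_p$. Then
$$
w\:L_{K(n+1)}(E_{n+1}\wedge BSL_1(R_n)_+)\to L_{K(n+1)}(E_{n+1}\wedge K(R_n))
$$
has an $E_{n+1}$-linear section.
\endproclaim

This is proved as Theorem~3.4. Thus a stable characteristic class of
$2$-vector bundles with values in $E_2$ is determined by its values in rank one.

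The closest earlier results concern the gerbes $K(\Z,3)\to BBU_\otimes$.
Ausoni \cite{Au10} obtained a higher Bott element from them. Ben-Moshe, Carmeli,
Schlank and Yanovski \cite{BMCSY} showed that they generate $K(ku)$ over
$K(L_{K(1)}S)$, after $K(2)$-localization. Gerbes turn out to account exactly
for the even part of $K(2)_*K(ku)$. The content of Theorem~0.1 lies in the odd
part, which has infinite rank over the even part.

Let $\Col$ be the module of $1$-forms $f$ on the formal group of $E_2$ that
satisfy $\Tr_{[p]}f=f$. The logarithmic derivative of a norm-compatible power
series, as in \cite{Co79}, is such a form. We write
$f=\sum_k f_k\,(x^k/k!)\,dx$, where $x$ is the logarithm of the formal group and
$f_k\in\pi_{2k+2}E_2$.

\proclaim{Theorem 0.2}
(a) For each $f\in\Col$ there is a map of spectra
$\rho_f\:K(ku)\to\Sigma^{-1}E_2$ such that
$$
\rho_f(\delta_k)=(1-p^{k-1})f_k\qquad\text{for all $k\ge1$.}
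$$

(b) The map $K(ku_p)^\wedge_p\to L_{K(2)}K(ku)$ is rationally injective on
$\pi_i$ for $i\ge4$.
\endproclaim

See Theorems~4.3 and~4.5. Part~(b) says that in these degrees the rational
theory is entirely visible in the $v_2$-periodic one.

Division polynomials of supersingular elliptic curves provide elements of
$\Col$. For even $r\ge4$ let $G_r=-B_r/2r+\sum_{i\ge1}\sigma_{r-1}(i)q^i$ be
the Eisenstein series of weight $r$, and let $G_r=0$ for other $r$.

\proclaim{Theorem 0.3}
For $p\ge5$ there is a map of spectra $\rho\:K(ku)\to\Sigma^{-1}L_{K(2)}tmf$
that vanishes rationally on $K(S)$ and satisfies
$$
\rho(\delta_{r-1})=2\,(1-p^{r-2})(3^{r+1}-2^{r+3}+5)\,G_r
\qquad\text{for all $r\ge2$.}
$$
For instance, $\rho(\delta_3)=(1-p^2)c_4$.
\endproclaim

This is proved in Section~5, where we also interpret it for $2$-vector bundles.

Section~1 is preparatory. It describes the Morava $E$-homology of
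$K(L_{T(n)}S)$ by Laurent series. The method combines the idea behind refined
$THH$, due to Efimov and Scholze and developed by Meyer and Wagner \cite{MW},
with Yuan's use of the circle action on a Tate construction \cite{Yu}. In
Section~2 we compute the cyclotomic trace of a unit in a spherical group ring
after restriction of scalars. A related calculation, for cyclotomic units,
occurs in \cite{BHM93}. In Section~3 the Fourier transform of Hopkins and Lurie
converts these units into units of $R_n$, which proves Theorem~0.1. Sections~4
and~5 make the calculation explicit for $n=1$.

\head \S1. A model by Laurent series \endhead

\subhead 1.1. Conventions \endsubhead
Fix a prime $p$ and an integer $n\ge1$. Put $m=n+1$, $L=L_{K(m)}$, $E=E_m$,
$e=\tau_{\ge0}E$ and $R=L_{T(n)}S$. Let $\G$ be the formal group of $E$, with a
coordinate $t$ of degree zero. Let $\m\subset E_0$ be the maximal ideal, with
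residue field $\F$. The $E$-module $\bar E=E/\m$ is a sum of suspensions of
$K(m)$.

We write $E[X]=L(E\wedge X)$ for a spectrum $X$, and
$E[Y]=E[\Sigma^\infty_+Y]$ for a space $Y$. A $K(m)$-local $E$-module is
pro-free if it is the localization of a free module. See \cite{HS99, App.~A}.

Algebraic $K$-theory is non-connective, and $THH$ and $TC$ are $p$-completed.
We use the following two theorems.

\roster
\item"(P)" A map of $S$-algebras that is a $T(n)$- and $T(m)$-equivalence
induces an equivalence on $LK(-)$. See \cite{LMMT24}, \cite{CMNN24}.
\item"(T)" For connective $A$, the cyclotomic trace $LK(A)\to LTC(A)$ is an
equivalence. See \cite{DGM13}, \cite{LMMT24}.
\endroster

We suppress signs, and inversions in abelian groups, that depend only on
conventions of orientation and variance. They replace a form $\omega$ below by
$\pm\omega$ or $\pm[-1]^*\omega$, and do not affect the theorems of the
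introduction.

\subhead 1.2. Inverting the Euler class \endsubhead
Give $e$ the trivial cyclotomic structure. For a connective cyclotomic spectrum
$X$ let
$$
N(X)=L\bigl((e\wedge X)^{hS^1}\bigr)\qquad\text{and}\qquad
P(X)=L\bigl((e\wedge X)^{tS^1}\bigr)\,.
$$
These are $E$-modules. Since $TC/p$ preserves colimits of connective cyclotomic
spectra \cite{CMM21, \S2}, the formula of \cite{NS18} identifies $E[TC(X)]$ with
the fiber of $\varphi-\can\:N(X)\to P(X)$.

On $e$-modules, $L$ inverts the periodicity class and completes at $\m$. Hence
$$
\pi_0N(S)=E_0[[t]]\qquad\text{and}\qquad\pi_0P(S)=E_0((t))^\wedge_\m\,.
$$
Because $e$ is complex oriented, $\can$ exhibits $P(X)$ as $L(N(X)[t^{-1}])$.
The map $\varphi$ is $E$-linear and semilinear for $t\mapsto[p](t)$. The element
$[p](t)$ is a unit of $\pi_0P(S)$, being nonzero modulo $\m$. Therefore
$\varphi$ factors uniquely and naturally as $\Phi\circ\can$, with $\Phi$ a
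semilinear endomorphism of $P(X)$.

Let $F(X)$ be the fiber of $\Phi-1$. From
$\varphi-\can=(\Phi-1)\circ\can$ we get a fiber sequence of exact functors
$$
\Sigma E[X_{hS^1}]\to E[TC(X)]\to F(X)\,.
\tag 1.3
$$
For a connective $S$-algebra $A$ we abbreviate $F(THH(A))$ to $F(A)$, and
likewise for $P$.

On $\F((t))$ the map $\Phi$ is $\F$-linear and multiplies orders of vanishing by
$p^m$. Thus
$$
\pi_0(F(S)/\m)=\F\qquad\text{and}\qquad
\pi_{-1}(F(S)/\m)=H:=\F((t))/(\Phi-1)\,.
$$
The map $E[TC(S)]\to F(S)$ is surjective on homotopy modulo $\m$. Indeed, the
connecting map of~(1.3) is the composite $F(S)\to P(S)\to P(S)/N(S)$, and the
invariants $\F\subset\F((t))$ lie in $\F[[t]]$.

\subhead 1.4. Free algebras on Moore spectra \endsubhead
Choose a tower $\{V_i\}$ of generalized Moore spectra of type $m$ under $S$,
such that $\colim_iDV_i$ is the fiber of $S_{(p)}\to L_n^fS_{(p)}$
\cite{HS99, \S4}. Let $B_i$ be the free $S$-algebra on the unital spectrum
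$S\to V_i$. It is connective. It is $L_n^f$-acyclic, being a retract of
$V_i\wedge B_i$. Freeness has two consequences.

\roster
\item"(i)" For a $p$-local $S$-algebra $Z$, the colimit of the spaces of algebra
maps $B_i\to Z$ is the fiber over $1$ of
$\Omega^\infty\colim_i(DV_i\wedge Z)\to\Omega^\infty Z$. It is contractible if
$Z$ is $L_n^f$-acyclic.
\item"(ii)" For $B_i$-$A$-bimodules $M$ and $M'$, the spectrum of bimodule maps
is the fiber of a natural map
$\map_A(M,M')\to D(V_i/S)\wedge\map_A(M,M')$.
\endroster

\proclaim{Lemma 1.5}
For each $i$ there is a $j\ge i$ such that $P(B_j)\to P(B_i)$ is null as a map
of $E$-modules.
\endproclaim

\demo{Proof}
We first show that the unit class in $\pi_0P(B_i)$ is zero. The commutative
$S$-algebra $Y=e^{tC_p}$ has an action of $S^1/C_p\cong S^1$. The universal
property of $THH$ gives an equivariant ring map $THH(Y)\to Y$. Together with the
trace and the cyclotomic Frobenius of $THH(B_i)$, it gives unit-preserving maps
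$$
K(Y\wedge B_i)\to(Y\wedge THH(B_i)^{tC_p})^{hS^1}
\to((e\wedge THH(B_i))^{tC_p})^{hS^1}\to P(B_i)\,.
$$
The last map uses \cite{NS18, II.4.2}. Now $LY=P(S)/[p](t)=0$, so the ring $Y$
is $T(m)$-acyclic by the nilpotence theorem. Also, $B_i$ is $T(n)$-acyclic. Hence
$LK(Y\wedge B_i)=0$ by~(P), and the unit class vanishes.

The map $P(B_j)\to P(B_j\wedge B_i)$ is the external product with this class, so
it is null. It remains to factor $B_j\to B_i$ through $B_j\wedge B_i$. The center
of $B_i$, which is its ring of bimodule endomorphisms, is $L_n^f$-acyclic by~(ii).
By~(i) it receives a map from some $B_j$. This gives an algebra map
$B_j\wedge B_i\to B_i$. By~(i) again, its restriction to $B_j$ agrees with the
map in the tower after increasing $j$. \qed
\enddemo

\proclaim{Proposition 1.6}
The map $E[K(S_p)]\to F(S)$ extends to an equivalence $E[K(R)]\simeq F(S)$,
compatibly with the automorphisms of $E$.
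\endproclaim

\demo{Proof}
By~(P) we may replace $R$ by $L_n^fS_p$. Let $A$ be any connective $p$-local
$S$-algebra, and let $\Cal C(A)$ be the category of $L_n^f$-acyclic perfect
$A$-modules. There is a localization sequence
$$
K(\Cal C(A))\to K(A)\to K(L_n^fA)\,.
$$
Let $\Cal C_i(A)$ be the category of $B_i$-$A$-bimodules that are perfect over
$A$. The forgetful functor $\colim_i\Cal C_i(A)\to\Cal C(A)$ is essentially
surjective by~(i). It is fully faithful by~(ii), since
$\colim_iD(V_i/S)=\Sigma^{-1}L_n^fS$. So it is an equivalence.

An object of $\Cal C_i(A)$ defines an exact functor from perfect $B_i$-modules to
perfect $A$-modules. The cyclotomic trace, followed by $F$, therefore gives maps
$$
K(\Cal C_i(A))\to\map_{\text{Cyc}}(THH(B_i),THH(A))\to\map_E(F(B_i),F(A))\,,
$$
natural in $A$ and $B_i$. By naturality for $S\to B_i$, evaluation on the unit
class recovers $K(\Cal C_i(A))\to K(A)\to F(A)$. The colimit of the right hand
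terms is zero by Lemma~1.5. We have thus constructed a natural null-homotopy of
$K(\Cal C(A))\to F(A)$, and hence a natural extension
$$
r_A\:E[K(L_n^fA)]\to F(A)\,.
$$

Now take $A=\tau_{\ge0}L_n^fS_p$. The negative homotopy groups of $L_n^fS_p$ are
torsion, so $L_n^fA=L_n^fS_p$. Moreover $A$ and $THH(A)$ are $T(m)$-acyclic. Thus
$E[K(A)]\to E[K(L_n^fA)]$ is an equivalence by~(P), and $E[K(A)]\to F(A)$ is an
equivalence by~(T) and~(1.3). So $r_A$ is an equivalence.

Naturality for $S_p\to A$ shows that $r_{S_p}$ is split injective. It is
surjective on homotopy modulo $\m$, by~(T) and Subsection~1.2. Hence it is an
equivalence. Every step is natural in $E$. \qed
\enddemo

\subhead 1.7. Functionals \endsubhead
Suppose that the Frobenius of $X$ lifts equivariantly to
$\Delta\:X\to X^{hC_p}$. We also write $\Delta$ for the induced self-map of
$X^{hS^1}$. Then $\varphi=\can\circ\Delta$, so $1-\Delta$ induces a map to the
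fiber of $\can$,
$$
\beta\:TC(X)\to\Sigma X_{hS^1}\,,\qquad\text{with}\quad\trf\circ\beta=1-\Delta\,.
$$
Here $\trf\:\Sigma X_{hS^1}\to X^{hS^1}$ is the circle transfer, and everything
is $p$-completed. For $X=S$ we obtain $\beta\:TC(S)\to\Sigma\CP_+$. In this case
$\trf$ is split injective, because $\can\circ\Delta=\varphi$ is an equivalence by
the Segal conjecture for $C_p$.

Let $M$ be $E$ or $\bar E$. A class $\omega\in M^{-2}(\CP)$ defines an
$E$-linear map
$$
P(S)\to P(S)/N(S)=\Sigma^2E[\CP]\to M\,.
$$
We call $\omega$ {\it invariant} if this map is unchanged by composition with
$\Phi$. Since $\pi_2E$ is the module of invariant differentials, we may identify
$E^{-2}(\CP)$ with the module of $1$-forms on $\G$.

\proclaim{Lemma 1.8}
(a) The $E$-linear maps $\lambda\:F(S)\to\Sigma^{-1}M$ correspond bijectively to
the $\Phi$-invariant $E_0$-linear maps $\lambda\:\pi_0P(S)\to\pi_0M$. Those with
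$\lambda(1)=0$ are exactly the maps $\lambda_\omega$ defined by invariant
classes $\omega$.

(b) The restriction of $\lambda_\omega$ to $TC(S)$ is $\omega\circ\beta$.

(c) For $M=E$, a form $\omega$ is invariant if and only if
$\Tr_{[p]}\omega=\omega$.
\endproclaim

\demo{Proof}
(a) The first claim holds because $P(S)$ is even and pro-free, and $M$ is even.
The operator $\Phi-1$ is bijective on $tE_0[[t]]$, so every $\lambda$ vanishes
there. Thus $\lambda(1)=0$ if and only if $\lambda$ factors through $P(S)/N(S)$.

(b) Consider the commutative square
$$
\CD
N(S) @>\can>> P(S)\\
@V{\Delta-1}VV @VV{\Phi-1}V\\
N(S) @>\can>> P(S)\,.
\endCD
$$
The cofiber of the diagonal is $\Sigma E[TC(S)]$. It maps to the cofiber
$\Sigma F(S)$ of the right edge, and by $\beta$ to the cofiber $\Sigma^2E[\CP]$
of the bottom edge. The two composites to the total cofiber agree. An invariant
$\omega$ extends over the total cofiber, and by~(a) any extension restricts to
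$\lambda_\omega$ on $\Sigma F(S)$.

(c) The class $t^{-i-1}$ maps to the fundamental class of $\Bbb CP^i$. By
Quillen's residue formula \cite{Qu69}, the functional defined by $\omega$ is
therefore $y\mapsto\Res(y\omega)$. Finally,
$\Res(\Phi(y)\,\omega)=\Res(y\Tr_{[p]}\omega)$. \qed
\enddemo

\head \S2. Units in spherical group rings \endhead

\subhead 2.1. The integral logarithm \endsubhead
Let $G=G_j$ be the cyclic group $\Z/p^j$, written multiplicatively. Then
$THH(S_p[G])=\Sigma^\infty_+\Cal LBG$ has a Frobenius lift $\Delta$, given by the
$p$-th power of loops \cite{BHM93}, \cite{NS18, IV.3}. A unit
$u\in\Z_p[G]^\times$ defines a class in $K_1(S_p[G])$. We use the same letter for
its images in $TC$ and $THH^{hS^1}$, and set
$$
\Gamma(u)=\beta(u)\in\pi_0(\Sigma^\infty_+\Cal LBG_{hS^1})^\wedge_p=\Z_p[G]\,.
$$
This is the logarithm of Oliver and Taylor \cite{Ol88}, as we now check. Let
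$\psi$ be the ring endomorphism given by $\psi(g)=g^p$.

\proclaim{Lemma 2.2}
If $u$ has augmentation $1$, then $\Gamma(u)=(1-\psi/p)\log u$.
\endproclaim

\demo{Proof}
Consider the identity $\trf\Gamma(u)=(1-\Delta)u$ in
$H_1(\Cal LBG;\Z_p)=\Omega^1_{\Z_p[G]/\Z_p}$. There the transfer becomes $d$, the
class of $u$ becomes $d\log u$, and $\Delta(g\,d\log h)=g^p\,d\log h$. Hence
$d\Gamma(u)=(1-\Delta)\,d\log u$.

Lift $u$ to $1+T\Z_p[[T]]$, where $\Z_p[[T]]=\lim_j\Z_p[G_j]$. Since $\Gamma$ is
natural in $G$, the same identity holds for power series, where
$\Delta=\psi^*/p$ on $1$-forms. So $\Gamma(u)$ and $(1-\psi/p)\log u$ have the
same derivative. Both have constant term zero, by naturality for $G\to1$. \qed
\enddemo

\subhead 2.3. Restriction of scalars \endsubhead
A perfect $S_p[G]$-module has an underlying perfect $S_p$-module with a
$G$-action. This defines a map
$$
\tau\:K(S_p[G])\to K(S_p)^{BG}\,,
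$$
and a compatible cyclotomic map on $THH$. The latter does not commute with the
Frobenius lifts, and the next result measures the failure.

For $g\in G$ of order $p^k$ let $\chi_g\:\langle g\rangle\to S^1$ send $g$ to
$\exp(2\pi i/p^k)$. Let $\tau_g$ be the stable map
$$
\tau_g\:\Sigma^\infty_+BG@>\tr>>\Sigma^\infty_+B\langle g\rangle
@>\chi_g>>\Sigma^\infty_+\CP\,.
$$

\proclaim{Proposition 2.4}
If $\Gamma(u)=\sum_ga_g\,g$, then $\beta\tau(u)=\sum_ga_g\,\tau_g$.
\endproclaim

\demo{Proof}
We first claim that, for $g$ of order $p^k$,
$$
\tau\Delta^i\trf(g)=\cases 0&\text{for $i<k$,}\\
\Delta^{i-k}\trf(\tau_g)&\text{for $i\ge k$.}\endcases
\tag 2.5
$$
Let $\trf_i\:\Sigma X^{hC_{p^i}}\to X^{hS^1}$ be the transfer for the circle
$S^1/C_{p^i}$. By naturality $\Delta\trf_i=\trf_{i+1}\Delta$. The left hand side
of~(2.5) is therefore $\trf_i\tau(\Delta^ig)$.

The class $\Delta^ig$ is the $C_{p^i}$-fixed point $(g,\dots,g)$ in the subdivided
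cyclic bar construction. Such a class is defined for an endomorphism of any
object, naturally for exact functors. For an endomorphism $g$ of a finite
spectrum $M$, or of a family of such, it is the equivariant trace of the cyclic
shift composed with $g^{\wedge p^i}$ on $M^{\wedge p^i}$. See \cite{MP22}, and
compare \cite{Sc98}.

For $M=\Sigma^\infty_+G$ this is the trace of a permutation, so it is the class of
the fixed set. That set is empty unless $g^{p^i}=1$. If $g^{p^i}=1$ it is $G$,
with $G$ acting by translation and $C_{p^i}$ acting through $g$.

For $i=k$ the action of $C_{p^k}$ is free. The class of this set is then the norm
of $\chi_g\circ\tr\:\Sigma^\infty_+BG\to\Sigma^\infty_+BC_{p^k}$, and $\trf_k$
takes it to $\trf(\tau_g)$, by transitivity of transfers. For $i>k$ the set is
inflated from $C_{p^k}$, and inflation is $\Delta^{i-k}$. This proves~(2.5).

Next, the component of constant loops is $\Sigma^\infty_+BG$ with the trivial
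cyclotomic structure. On it $\tau$ comes from a map of $BG\times BG$ to the
groupoid of finite sets, hence from a map of spectra with trivial cyclotomic
structures. So $\tau$ commutes with $\Delta$ on this component. The map $\Delta^j$
takes values there, and $(1-\Delta)u=\trf\Gamma(u)$. Hence
$$
(1-\Delta)\tau\Delta^ju=\tau\Delta^j\trf\Gamma(u)\,.
$$

Now write $u=\sum_{i<j}\Delta^i\trf\Gamma(u)+\Delta^ju$ in $THH^{hS^1}$. If $g$
has order $p^{k(g)}$, then~(2.5) gives
$$
(1-\Delta)\tau(u)=\sum_ga_g\Bigl((1-\Delta)\sum_{i=k(g)}^{j-1}\Delta^{i-k(g)}
+\Delta^{j-k(g)}\Bigr)\trf(\tau_g)=\sum_ga_g\trf(\tau_g)\,.
$$
The left hand side is $\trf\beta\tau(u)$, and $\trf$ is split injective. \qed
\enddemo

\head \S3. The splitting principle \endhead

\subhead 3.1. Cyclotomic extensions and Fourier transforms \endsubhead
The ring $R_n$ is a direct factor of the $T(n)$-local group ring
$R[B^nC_{p^\infty}]$. It lifts Westerland's $K(n)$-local analogue of $KU_p$
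\cite{We17}. Let $A_j=C_{p^j}\subset S^1$, with character group $G_j$. We use the
following known results.

\roster
\item"(A)" The assembly map $E[K(R)\wedge BG_+]\to E[K(R[G])]$ is an equivalence
for $G=G_j$ and for $G=B^nC_{p^\infty}$. See \cite{CMNN24}, \cite{BMCSY}.
\item"(F)" The $E$-algebra maps $\varepsilon\:E[B^mC_{p^\infty}]\to E$ form a copy
of $\Z_p$, and $\pi_0E[B^mC_{p^\infty}]$ is the ring of continuous $E_0$-valued
functions on it. For $\varepsilon\in\Z_p^\times$ the pairing
$BG_j\times B^nA_j\to B^mC_{p^\infty}$ induces an equivalence of Hopf algebras
$\Cal F_\varepsilon\:E[BG_j]\to E^{B^nA_j}$. See \cite{HL13, 5.3.26},
\cite{BCSY}.
\item"(C)" Under~(A), $E[K(R_n)]$ is the factor of
$E[K(R)\wedge(B^mC_{p^\infty})_+]$ that corresponds to
$\Z_p^\times\subset\Z_p$. This is the cyclotomic redshift theorem of
\cite{BMCSY}.
\item"(D)" Transfer along the diagonal defines an equivalence
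$D\:E[BG]\to E^{BG}$ for finite $G$. It carries the map induced by the inclusion
of a subgroup to the transfer. See \cite{St00}.
\endroster

By~(C), each $\varepsilon\in\Z_p^\times$ gives a retraction
$\varepsilon\:E[K(R_n)]\to E[K(R)]$. By~(A), a unit $u\in\Z_p[G_j]^\times$ of
augmentation $1$ determines a class
$$
\mu(u)\in\pi_1E[K(R)\wedge BG_{j+}]\,.
$$

The pairing $G_j\times B^nA_j\to B^nC_{p^\infty}$ is a family of group
homomorphisms parametrized by $B^nA_j$. It induces a family of ring maps
$R[G_j]\to R_n$. This takes $u$ to a family of units
$\hat u\:B^nA_j\to SL_1(R_n)$, with class $w(\hat u)\in\pi_1K(R_n)^{B^nA_j}$.

\proclaim{Lemma 3.2}
We have $\tau(u)=(1\wedge D)\mu(u)$ in $\pi_1E[K(R)]^{BG_j}$, and
$\varepsilon w(\hat u)=(1\wedge\Cal F_\varepsilon)\mu(u)$ in
$\pi_1E[K(R)]^{B^nA_j}$.
\endproclaim

\demo{Proof}
The composite of assembly with $\tau$ is $K(R)$-linear. It is given by the
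$(G_j\times G_j)$-set $G_j$, which also defines $D$. The second formula is the
naturality of assembly for the family of homomorphisms above. \qed
\enddemo

By Proposition~1.6, $\bar E_*K(R)$ is $\F$ in even degrees and $H$ in odd degrees.
Let $U\subset H$ be the span of the images of the homomorphisms
$$
\tau(u)_*\:\bar E_{-2}(BG_j)\to\bar E_{-1}K(R)=H\,,
$$
for all $j$ and all units $u$ of augmentation $1$.

\proclaim{Proposition 3.3}
$U=H$.
\endproclaim

\demo{Proof}
First let $\lambda\:H\to\F$ vanish on $U$ and on the class of $1\in\F((t))$. By
Lemma~1.8 it is $\lambda_\omega$ for some $\omega\in\bar E^{-2}(\CP)$. By the same
lemma and Proposition~2.4,
$$
\sum_ga_g\tr_{\langle g\rangle}^{G_j}(\chi_g^*\omega)=0
\qquad\text{whenever}\quad\Gamma(u)=\sum_ga_g\,g\,.
$$

Let $g$ generate $G_j$. Choose $u$ with $\log u\equiv p(g-1)$ modulo $p^2$. For
odd $p$ take $u=1+p(g-1)$. For $p=2$ take $u=1+2y$ with
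$y=\sum_{i<j}(g-1)^{2^i}$, since then $\log u\equiv2(y+y^2)$ modulo $4$. By
Lemma~2.2, $\Gamma(u)\equiv1-g^p$ modulo $p$.

Put $C=\langle g^p\rangle$. Restriction from $BG_j$ to $BC$ is surjective in
$\bar E$-cohomology, so $\tr_C^{G_j}$ is injective by~(D). Therefore
$$
\chi_{g^p}^*\omega=\tr_1^C(\omega(0))\qquad\text{in}\quad
\bar E^*(BC)=\bar E^*[t]/(t^q)\,,\quad q=|C|^m\,.
$$
The right hand side is annihilated by $t$. So $\omega$ is divisible by $t^{q-1}$.
Since $j$ is arbitrary, $\omega=0$. We have proved that $H=U+\F\cdot1$.

Suppose that $U\ne H$, and let $\lambda\:H\to H/U\cong\F$ be the quotient map. As
a functional on $\F((t))$ it kills $t\F[[t]]$ but not $1$. Hence
$\lambda(y)=\Res(y\,h\,\eta)$, where $\eta$ is an invariant differential and
$h\in\F((t))$ has a simple pole.

The central element $a=1+p$ of the stabilizer group acts on $E$. It acts on $H$
by the $\F$-linear substitution $t\mapsto[a](t)$. It preserves $U$, which is
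defined by maps of spectra, and it fixes $1$. Thus it fixes $\lambda$, and so it
fixes $h\eta$. As $[a]^*\eta=a\eta=\eta$ over $\F$, it fixes the coordinate $1/h$.
Then $[a]$ is the identity, which is impossible at finite height. \qed
\enddemo

\proclaim{Theorem 3.4}
The map $w\:E[BSL_1(R_n)]\to E[K(R_n)]$ has an $E$-linear section. For $n=1$ the
same holds for $w\:E[BBU_\otimes]\to E[K(ku)]$.
\endproclaim

\demo{Proof}
By~(C), $\bar E_*K(R_n)$ consists of the locally constant functions from
$\Z_p^\times$ to $\bar E_*K(R)$. For each $u$, multiply the adjoint of $\hat u$
with the tautological map to get
$$
B^mC_{p^\infty}\times S^1\times B^nA_j\to BSL_1(R_n)\,.
$$
Let $W\subset\bar E_*K(R_n)$ be the span of the images of the homology of these
spaces. Since $w$ is a ring map, $W$ is a module over the locally constant
functions $\Z_p^\times\to\F$. It contains the even part.

By Lemma~3.2, and because $D$ and $\Cal F_\varepsilon$ are equivalences,
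$\varepsilon w(\hat u)$ and $\tau(u)$ have the same image in $H$. So the values
at $\varepsilon$ of the odd elements of $W$ include $U$, which is $H$ by
Proposition~3.3. A submodule of the locally constant functions that takes all
values at every point is the whole module. Hence $W=\bar E_*K(R_n)$.

The spaces above have pro-free $E$-homology, by~(F). Thus a basis of
$\bar E_*K(R_n)$ lifts to $\pi_*E[BSL_1(R_n)]$. The pro-free module on these lifts
maps to $E[K(R_n)]$ by an equivalence, which gives the section.

Finally, $BBU_\otimes\to BSL_1(KU_p)$ is a $p$-adic equivalence, and
$LK(ku)\simeq LK(KU_p)$ by~(P). \qed
\enddemo

\head \S4. Regulators and reciprocity \endhead

\subhead 4.1. Coleman forms \endsubhead
From now on $n=1$, so $\G$ has height two. Fix $\varepsilon\in\Z_p^\times$, and
regard $1$-forms as functions by dividing by an invariant differential. By
Lemma~1.8(c), $\Col$ is the module of invariant classes in $E^{-2}(\CP)$. Its
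defining condition reads
$$
\sum_{pz'=z}\omega(z')=p\,\omega(z)\,.
$$
Let $\chi\:G_j\to S^1$ be the character $\chi_g$ of the standard generator. For
$\omega\in\Col$ put
$$
\nu_j=D^{-1}(\chi^*\omega)\in\pi_2E[BG_j]\qquad\text{and}\qquad
\hat\omega_j=\Cal F_\varepsilon(\nu_j)\in E^{-2}(BA_j)\,.
$$

\proclaim{Lemma 4.2}
The projection $G_{j+1}\to G_j$ takes $\nu_{j+1}$ to $\nu_j$. The classes
$\hat\omega_j$ are the restrictions of a unique $\hat\omega\in\Col$, and
$\omega\mapsto\hat\omega$ is an automorphism of $\Col$. It commutes with $[-1]^*$.
Multiplying $\varepsilon$ by $c\in\Z_p^\times$ replaces the function
$\hat\omega(y)$ by $\hat\omega(cy)$.
\endproclaim

\demo{Proof}
Extend scalars to an algebraic closure of the fraction field of $E_0$. By
character theory \cite{HKR00}, $E^0(BG_j)$ and $E^0(BA_j)$ become the functions
on the finite group $\G[p^j]\cong(\Z/p^j)^2$. Dually, $\pi_0E[BG_j]$ becomes the
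measures on that group. The character of the $(G_j\times G_j)$-set $G_j$ is $p^j$
on the diagonal and zero elsewhere. So $\nu_j$ has mass $p^{-j}\omega(z)$ at $z$.
The projection $G_{j+1}\to G_j$ induces $z\mapsto pz$, and the first claim follows.

Being an isomorphism of Hopf algebras, $\Cal F_\varepsilon$ is given by a perfect
pairing $\langle-,-\rangle_j$ on $\G[p^j]$, with values in roots of unity. Thus
$$
\hat\omega_j(y)=p^{-j}\sum_{z\in\G[p^j]}\langle z,y\rangle_j\,\omega(z)\,.
$$
By naturality, $\langle z,y\rangle_{j+1}$ equals $\langle pz,y\rangle_j$ if
$p^jy=0$, and equals $\langle z,py\rangle_j$ if $p^jz=0$.

Consider two operators from functions on $\G[p^{j+1}]$ to functions on $\G[p^j]$.
One is restriction, and the other is $1/p$ times summation over the fibers of
$p$. The identities above show that the transform interchanges them. Since
$E^*(\CP)=\lim_jE^*(BA_j)$, an element of $\Col$ is the same as a sequence of
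integral classes that is compatible with both operators. The transform
$\Cal F_\varepsilon D^{-1}$ is bijective on integral classes at each level. It is
therefore an automorphism of $\Col$. The last two claims are visible in the
formula. \qed
\enddemo

For $\omega\in\Col$ we define the regulator $\rho^\omega$ as the composite
$$
K(ku_p)\to E[K(KU_p)]@>\varepsilon>>E[K(R)]\simeq F(S)
@>\lambda_\omega>>\Sigma^{-1}E\,.
$$
For $f\in\Col$ we set $\rho_f=\rho^\omega$, where $\hat\omega=f$.

\proclaim{Theorem 4.3}
Let $\omega\in\Col$ and $f=\hat\omega$.

(a) The restriction of $\rho^\omega$ to $K(S_p)$ is $\omega\circ\beta$.

(b) For all $k\ge1$, $\rho^\omega(\delta_k)=(1-p^{k-1})f_k$.
\endproclaim

\demo{Proof}
(a) This follows from Proposition~1.6 and Lemma~1.8(b).

(b) Looping $\rho^\omega\circ w$ gives a primitive class
$\theta\in E^{-2}(BU_\otimes)$. Rationally, the primitive classes on $BU_\otimes$
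are spanned by the components of $\operatorname{ch}\log$. So for any unit $v$ of
virtual dimension one,
$$
\theta(v)=\sum_k\rho^\omega(\delta_k)\operatorname{ch}_k(\log v)
$$
in rational cohomology.

Take $v\in1+T\Z[[T]]\subset ku^0(\CP)$, where $1+T$ is the tautological line
bundle. Its restriction to $BA_j$ is $\hat u$, where $u\in\Z_p[G_j]$ is the image
of $v$. Write $\Gamma(u)=\sum_ga_g\,g$. By Lemma~3.2, Lemma~1.8(b) and
Proposition~2.4,
$$
\theta(\hat u)=\Cal F_\varepsilon D^{-1}
\sum_ga_g\tr_{\langle g\rangle}^{G_j}(\chi_g^*\omega)\,.
$$
Regard $g\in\Z/p^j$ as an endomorphism of $G_j$ and of $A_j$. It factors as a
projection followed by the inclusion of $\langle g\rangle$. By~(D) and Lemma~4.2,
$D^{-1}\tr_{\langle g\rangle}^{G_j}(\chi_g^*\omega)=g_*\nu_j$. Since
$\Cal F_\varepsilon g_*=g^*\Cal F_\varepsilon$, we get
$\theta(\hat u)=\sum_ga_g\,g^*f$.

Now let $j$ tend to infinity. If $\gamma$ is the measure on $\Z_p$ with
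$\Gamma(v)=\int(1+T)^a\,d\gamma(a)$, then
$$
\theta(v)=\int f([a](t))\,d\gamma(a)
=\sum_kf_k\,\frac{x^k}{k!}\int a^k\,d\gamma(a)
=\sum_kf_k\operatorname{ch}_k(\Gamma(v))\,.
$$
By Lemma~2.2,
$\operatorname{ch}_k(\Gamma(v))=(1-p^{k-1})\operatorname{ch}_k(\log v)$. Taking
$v=1+T^k$ and comparing coefficients of $x^k$ proves the claim. \qed
\enddemo

The operator $(1-\psi/p)\log$ is also Rezk's logarithm for $KU_p$ \cite{Re06}. So
the regulator of a unit is the additive characteristic class defined by
$\hat\omega$, evaluated on its logarithm.

\proclaim{Lemma 4.4}
For each $k\ge1$ there is an $f\in\Col$ with $f_k\ne0$.
\endproclaim

\demo{Proof}
Let $\Psi$ be the operator $\Tr_{[p]}$ on forms, regarded as acting on $E_0[[t]]$.
Then $\Psi(\Phi(a)b)=a\Psi(b)$ and $\Psi(1)=p$. The trace on forms along a finite
faithfully flat map is surjective, so we can choose $h$ with $\Psi(h)=1$.

Put $s(a)=h\,\Phi(a)$ and $b=(1-ph)\,\Phi(t^k)$. Then $\Psi s=1$ and $\Psi(b)=0$.
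The sum $f=\sum_{i\ge0}s^i(b)$ converges $(\m,t)$-adically, and $\Psi(f)=f$. Its
leading term is
$$
\frac{p^k(1-p\,h(0))}{1-p^kh(0)}\,t^k\,,
$$
which is nonzero. \qed
\enddemo

\proclaim{Theorem 4.5}
For $i\ge4$, the homomorphism
$\pi_i(K(ku_p)^\wedge_p)\otimes\Q\to\pi_i(L_{K(2)}K(ku))\otimes\Q$ is injective.
\endproclaim

\demo{Proof}
In positive degrees $K(S_p)^\wedge_p$ agrees with $TC(S)$, and $\beta$ is a
rational isomorphism \cite{BHM93}, \cite{DGM13}. The map
$K(S_p)^\wedge_p\to K(\Z_p)^\wedge_p$ is a rational equivalence. The relative term
for $ku_p\to H\Z_p$ is the $p$-completion of that for $ku\to H\Z$, which has
finite type \cite{DGM13}.

By \cite{AR12} the source therefore vanishes for even $i$. For $i=2k+1$ it has a
$\Q_p$-basis $\{y_k,\delta_k\}$, where $y_k$ comes from $K(S_p)$. By
Theorem~4.3(a) we can normalize $y_k$ so that $\rho^\omega(y_k)=\omega_k$.

Suppose that $ay_k+b\delta_k$ maps to zero, where $k\ge2$. The regulators factor
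through $L_{K(2)}K(ku)$, so
$$
a\,\omega_k+b\,(1-p^{k-1})\,c^k\,(\hat\omega)_k=0
$$
for all $\omega\in\Col$ and $c\in\Z_p^\times$. Here $(\hat\omega)_k$ is the $k$-th
coefficient, and we have varied $\varepsilon$ as in Lemma~4.2. Choose $\omega$ with
$(\hat\omega)_k\ne0$ and vary $c$, to get $b=0$. Then choose $\omega$ with
$\omega_k\ne0$, to get $a=0$. \qed
\enddemo

\remark{Remark 4.6}
The gerbe class $\delta_1\in K_3(ku)$ is killed by every $\rho_f$. This is as it
must be, since $E[K(\Z,3)]$ is even.
\endremark

\head \S5. Eisenstein series and two-vector bundles \endhead

\subhead 5.1. Division polynomials \endsubhead
Let $p\ge5$, and let $C$ be the universal deformation of a supersingular elliptic
curve over $\F$. Its formal group is that of a Lubin--Tate spectrum $E=E_C$, and
$C[p]=\G[p]$. Let $\psi_c$ be the $c$-th division polynomial of a Weierstrass
model. It has divisor $C[c]-c^2(0)$. Set
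$$
\Theta=\psi_2^8/\psi_3^3\qquad\text{and}\qquad f=d\log\Theta\,.
$$
Norm relations for such functions are the basis of the theory of elliptic units;
see \cite{Ka04, \S1}.

\proclaim{Lemma 5.2}
The form $f$ lies in $\Col$, and $f_{r-1}=2\,(3^{r+1}-2^{r+3}+5)\,G_r$ for all
$r\ge1$.
\endproclaim

\demo{Proof}
The divisor of $\Theta$ is $8\,C[2]-3\,C[3]-5\,(0)$. It is disjoint from the zero
section, so $\Theta$ is a unit on $\G$. It is fixed by $[p]_*$, so the norm of
$\Theta$ along $[p]$ is a constant multiple of $\Theta$. Hence $\Tr_{[p]}f=f$ on
$C$. This remains true on $\G$, because $C[p]=\G[p]$.

The coefficients are universal polynomials in those of the Weierstrass equation,
so we may compute them over the complex numbers. There
$\psi_c=\pm\sigma(cx)/\sigma(x)^{c^2}$, where the Weierstrass function satisfies
$\log\sigma(x)=\log x-\sum_r2G_r\,x^r/r!$. So, up to a constant,
$$
\log\Theta=\sum_r\bigl(3\,(3^r-9)-8\,(2^r-4)\bigr)\,2G_r\,x^r/r!\,.
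$$
Now differentiate. \qed
\enddemo

\demo{Proof of Theorem 0.3}
The regulators $\rho_f$, one for each supersingular curve, define a map
$K(ku)\to\Sigma^{-1}\prod_CE_C$. By Theorem~4.3(b) and Lemma~5.2, it takes
$\delta_{r-1}$ to the image of the modular form in the statement.

As a function, $f$ is odd. So is the form $\omega$ with $\hat\omega=f$, by
Lemma~4.2. Thus $\omega_k=0$ for even $k$. The rational homotopy of $K(S)$ lies in
degree $0$ and in degrees $2k+1$ with $k$ even, by Borel's theorem. So the
regulators vanish on it, by Theorem~4.3(a).

For $p\ge5$, $\pi_*L_{K(2)}tmf$ is the completion of $\Z_p[c_4,c_6,\Delta^{-1}]$ at
$(p,v_1)$, where $\Delta$ now denotes the discriminant. This is a finite product of
complete graded local rings. Over it $\prod_C\pi_*E_C$ is complete and faithfully
flat. So over each factor it is pro-free, with $1$ as part of a basis. Hence the
unit $L_{K(2)}tmf\to\prod_CE_C$ has a module retraction. Composing with that
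retraction gives $\rho$. \qed
\enddemo

\subhead 5.3. Modular invariants \endsubhead
Let $\Cal E$ be a virtual $2$-vector bundle over a finite complex $X$. Its
rational determinant bundle $|\Cal E|\:X\to(BBU_\otimes)_\Q$, in the sense of
\cite{AR12}, has components $d_k(\Cal E)\in H^{2k+1}(X;\Q)$ dual to the classes
$\delta_k$. Theorem~0.3 assigns to $\Cal E$ a class
$$
\rho(\Cal E)\in(L_{K(2)}tmf)^{-1}(X)\,,
$$
which is natural in $X$ and additive for direct sums. Its Chern character is
$$
\sum_{r\ge4}2\,(1-p^{r-2})(3^{r+1}-2^{r+3}+5)\,G_r\cdot d_{r-1}(\Cal E)\,.
$$
So a $2$-vector bundle has a characteristic class whose periods are classical
modular forms, and these depend only on its determinant bundle.

\remark{Remark 5.4}
The construction is homotopy-theoretic and works at one prime at a time. It does
not produce the conformal field theory envisaged in \cite{AR12}. We do not know
whether $\rho$ lifts to $\Sigma^{-1}TMF_p$. Nor do we know whether Theorem~0.1(c)
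holds with $E_n$ in place of $R_n$, for $n\ge2$.
\endremark

\head References \endhead

\noindent [AR02] C.~Ausoni and J.~Rognes, Algebraic $K$-theory of topological
$K$-theory, Acta Math.~188 (2002).

\noindent [AR12] C.~Ausoni and J.~Rognes, Rational algebraic $K$-theory of
topological $K$-theory, preprint of August 2007; Geom.~Topol.~16 (2012).

\noindent [Au10] C.~Ausoni, On the algebraic $K$-theory of the complex $K$-theory
spectrum, Invent.~Math.~180 (2010).

\noindent [BDR04] N.~A.~Baas, B.~I.~Dundas and J.~Rognes, Two-vector bundles and
forms of elliptic cohomology, London Math.~Soc.~Lecture Notes 308 (2004).

\noindent [BDRR11] N.~A.~Baas, B.~I.~Dundas, B.~Richter and J.~Rognes, Stable
bundles over rig categories, J.~Topol.~4 (2011).

\noindent [BCSY] T.~Barthel, S.~Carmeli, T.~M.~Schlank and L.~Yanovski, The
chromatic Fourier transform, arXiv:2210.12822.

\noindent [BMCSY] S.~Ben-Moshe, S.~Carmeli, T.~M.~Schlank and L.~Yanovski, Descent
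and cyclotomic redshift for chromatically localized algebraic $K$-theory,
arXiv:2309.07123.

\noindent [BHM93] M.~B\"okstedt, W.~C.~Hsiang and I.~Madsen, The cyclotomic trace
and algebraic $K$-theory of spaces, Invent.~Math.~111 (1993).

\noindent [CMM21] D.~Clausen, A.~Mathew and M.~Morrow, $K$-theory and topological
cyclic homology of henselian pairs, J.~Amer.~Math.~Soc.~34 (2021).

\noindent [CMNN24] D.~Clausen, A.~Mathew, N.~Naumann and J.~Noel, Descent and
vanishing in chromatic algebraic $K$-theory via group actions on ring spectra,
Ann.~Sci.~\'Ec.~Norm.~Sup\'er.~57 (2024).

\noindent [Co79] R.~Coleman, Division values in local fields, Invent.~Math.~53
(1979).

\noindent [DGM13] B.~I.~Dundas, T.~Goodwillie and R.~McCarthy, The local structure
of algebraic $K$-theory, Springer, 2013.

\noindent [HKR00] M.~Hopkins, N.~Kuhn and D.~Ravenel, Generalized group characters
and complex oriented cohomology theories, J.~Amer.~Math.~Soc.~13 (2000).

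\noindent [HL13] M.~Hopkins and J.~Lurie, Ambidexterity in $K(n)$-local stable
homotopy theory, preprint, 2013.

\noindent [HS99] M.~Hovey and N.~Strickland, Morava $K$-theories and localisation,
Mem.~Amer.~Math.~Soc.~139 (1999).

\noindent [Ka04] K.~Kato, $p$-adic Hodge theory and values of zeta functions of
modular forms, Ast\'erisque 295 (2004).

\noindent [LMMT24] M.~Land, A.~Mathew, L.~Meier and G.~Tamme, Purity in
chromatically localized algebraic $K$-theory, J.~Amer.~Math.~Soc.~37 (2024).

\noindent [MP22] C.~Malkiewich and K.~Ponto, Periodic points and topological
Hochschild homology, Int.~Math.~Res.~Not. (2022).

\noindent [MW] S.~Meyer and F.~Wagner, $q$-Hodge complexes and refined $TC^-$,
arXiv:2410.23115.

\noindent [NS18] T.~Nikolaus and P.~Scholze, On topological cyclic homology, Acta
Math.~221 (2018).

\noindent [Ol88] R.~Oliver, Whitehead groups of finite groups, London
Math.~Soc.~Lecture Notes 132 (1988).

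\noindent [Qu69] D.~Quillen, On the formal group laws of unoriented and complex
cobordism theory, Bull.~Amer.~Math.~Soc.~75 (1969).

\noindent [Re06] C.~Rezk, The units of a ring spectrum and a logarithmic cohomology
operation, J.~Amer.~Math.~Soc.~19 (2006).

\noindent [Sc98] C.~Schlichtkrull, The transfer map in topological Hochschild
homology, J.~Pure Appl.~Algebra 133 (1998).

\noindent [St00] N.~Strickland, $K(n)$-local duality for finite groups and
groupoids, Topology 39 (2000).

\noindent [We17] C.~Westerland, A higher chromatic analogue of the image of $J$,
Geom.~Topol.~21 (2017).

\noindent [Yu] A.~Yuan, Examples of chromatic redshift in algebraic $K$-theory,
arXiv:2111.10837.

\enddocument
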